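\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}

\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}
\def\<{\langle}\def\>{\rangle}
\def\hp{\tfrac{\pi}{2}}

\begin{document}

\title{\bf Two-dimensional Artin groups with and without\\ CAT(0) structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an Artin group with four generators and geometric dimension $2$ which
acts properly and cocompactly on no CAT(0) space, of any dimension. In the
other direction, we prove that a $2$-dimensional Artin group is CAT(0) whenever
its defining graph has no Euclidean triangle. This covers all Artin groups of
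extra-large type, and completes the proof that every 3-generator Artin group is
CAT(0). Four is therefore the least number of generators of an Artin group
which is not CAT(0).
\end{abstract}

A group is called CAT(0) if it acts \emph{geometrically}, that is, properly and
cocompactly by isometries, on a proper CAT(0) space. Let $\Gamma$ be a finite
simple graph whose edges $st$ carry integer labels $m_{st}\geq2$. The Artin
group $A_\Gamma$ is generated by the vertices of $\Gamma$, subject to a
relation $(s,t)_{m_{st}}=(t,s)_{m_{st}}$ for each edge, where $(s,t)_m$ is the
word $sts\cdots$ with $m$ letters. We write $A(m)$ when $\Gamma$ is an edge and
$A(m,n,p)$ when it is a triangle. The group $A_\Gamma$ is
\emph{$2$-dimensional} if $\frac1m+\frac1n+\frac1p\leq1$ for the labels of each
triangle of $\Gamma$. It then has a finite Eilenberg--Mac~Lane complex of
dimension at most $2$ \cite{CD}. The triangles giving equality, namely
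$(3,3,3)$, $(4,4,2)$ and $(6,3,2)$, are called \emph{Euclidean}.

N.~Brady and Crisp \cite{BC} showed that $A(m,n,2)$, for $m,n$ odd, has no
proper semi-simple action on a $2$-dimensional CAT(0) complex. They also showed
that, with finitely many exceptions, these groups act geometrically on
$3$-dimensional ones. Two things were left undecided: whether raising the
dimension always removes the obstruction for a $2$-dimensional Artin group, and
whether the exceptions, such as $A(7,3,2)$, are CAT(0) at all. We settle both.

Our first result is an obstruction which persists in every dimension.

\begin{thmA}
Let $A_\Gamma$ be a $2$-dimensional Artin group. Suppose that $\Gamma$ has a
triangle with labels $(4,4,2)$ whose three vertices are conjugate in
$A_\Gamma$. Then $A_\Gamma$ is not CAT(0).
\end{thmA}

The two ends of an edge with odd label are conjugate. So Theorem~A applies to
the $2$-dimensional Artin group with generators $a,b,c,d$ and labels
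\[
m_{ab}=m_{bc}=4,\qquad m_{ac}=2,\qquad m_{ad}=m_{bd}=m_{cd}=5 .
\]
The first Artin group which is not CAT(0) was found recently by OpenAI
\cite{OAI}. It has $116$ generators and contains braid groups on $40$ strings,
so it is far from $2$-dimensional.

Our second result says that only Euclidean triangles can cause such a failure.

\begin{thmB}
Suppose that $\frac1m+\frac1n+\frac1p<1$ for the labels of each triangle of
$\Gamma$. Then $A_\Gamma$ is the fundamental group of a compact locally CAT(0)
space of dimension at most $6$.
\end{thmB}

In particular, Artin groups of extra-large type (all labels at least $4$) are
CAT(0). Haettel \cite{Hae} proved this when all labels are at least $5$.
Earlier cases are due to T.~Brady and McCammond \cite{BM}, to Hanham
\cite{Han}, and to Brady and Crisp, whose theorem on many generators excludes a
list of triangles, $(4,4,4)$ among them. The 3-generator groups outside
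Theorem~B are already known to be CAT(0), and we obtain:

\begin{corC}
Every Artin group with at most three generators is CAT(0), and there is one
with four generators which is not.
\end{corC}

The proof of Theorem~A plays two kinds of constraint against each other. Linear
relations between translation lengths come from centralizers, as in Kapovich
and Leeb \cite{KL}; see also \cite{Bri} and, for the 4-string braid group,
\cite{CP}. Inequalities between angles come from circuits of flat sectors, as
in Crisp \cite{Cr} and in \cite{OAI}. What is new is that the two systems are
incompatible for $A(4,4,2)$ when the generators have equal lengths. For
Theorem~B we glue dihedral blocks together, following the scheme of \cite{BC}
and \cite{Hae}. Our blocks are new. They realize, up to an arbitrarily small
error, the angle $\pi-\pi/m$ of the Moussong metric used in \cite{CD}. The
price is that they are neither $3$-dimensional nor piecewise Euclidean.

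Section~\ref{S1} collects the CAT(0) geometry that we use. In Section~\ref{S2}
we derive the constraints on $A(4,4,2)$, and in Section~\ref{S3} we show that
they have no solution, which proves Theorem~A. Section~\ref{S4}, which is
independent of Sections \ref{S2} and~\ref{S3}, proves Theorem~B.
Section~\ref{S5} contains Corollary~C, a remark on CAT(0) dimension, and some
questions.

\section{Convexity and periodic flats in CAT(0) spaces}\label{S1}

Our reference is \cite{BH}. We use the following facts without further comment.
A complete, simply connected, locally CAT(0) space is CAT(0), and a closed,
connected, locally convex subset of it is convex (II.4.1, II.4.14). Gluing
CAT(0) spaces along complete convex subsets gives a CAT(0) space (II.11.1,
II.11.3). The Euclidean cone on a metric graph is CAT(0) when the graph has no
circuit shorter than $2\pi$ (II.3.14). Finally, if $Y$ is a complete CAT(0)
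space and $G\colon Y\to(0,\infty)$ is convex, then $Y\times\R$ with the warped
metric $dy^2+G(y)^2d\theta^2$ is CAT(0), by Alexander and Bishop \cite{AB}.

Let a torsion free group act geometrically on a CAT(0) space $X$. Each
$g\neq1$ has a translation length $\ell(g)>0$ and an attracting point $g^+$ in
the Tits boundary $\partial_TX$. If $\<g,h\>\cong\Z^2$, this subgroup acts by
translations on a flat plane (II.7.1), and we write $\angle(g,h)\in(0,\pi)$ for
the angle between the two translations. Lengths and angles are invariant under
conjugation. The minset of $g$ splits as $Y\times\R$, and the centralizer of
$g$ acts on the factor $\R$ by translations (II.6.8). Hence:

\begin{lemma}\label{char}
There is a homomorphism from the centralizer of $g$ to $\R$ which sends $g$ to
$\ell(g)$, and sends $h$ to $\ell(h)\cos\angle(g,h)$ whenever
$\<g,h\>\cong\Z^2$.
\end{lemma}

The next lemma is where the dimension of the group enters.

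\begin{lemma}\label{circuit}
Let $G$ have a finite $2$-dimensional $K(G,1)$ and act geometrically on a
CAT(0) space $X$. Let $g_1,\dots,g_n\in G$, with $n\geq4$ and indices modulo
$n$. Suppose that $H_i=\<g_i,g_{i+1}\>\cong\Z^2$, that
$H_{i-1}\cap H_i=\<g_i\>$, and that non-consecutive $H_i$ intersect trivially.
Then $\sum_i\angle(g_i,g_{i+1})\geq2\pi$.
\end{lemma}

\begin{proof}
The universal cover of the $K(G,1)$ is uniformly contractible and
quasi-isometric to $X$. A $3$-dimensional flat in $X$ would therefore give a
continuous quasi-isometric embedding of $\R^3$ in this $2$-complex. Pulling
back a fine open cover, we would cover $\R^3$ by uniformly bounded open sets
with multiplicity at most $3$, contrary to Lebesgue's covering theorem. So $X$
has no such flat. By Kleiner \cite[Theorems A and C]{Kl}, the largest dimension
of a flat in $X$ exceeds by one the largest covering dimension of a compact
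subset of $\partial_TX$. Thus these subsets have dimension at most $1$.

Let $\Pi_i$ be a flat for $H_i$. Since the action is proper, the points within
a given distance of both $\Pi_i$ and $\Pi_j$ lie within bounded distance of an
orbit of $H_i\cap H_j$. So the circles $\partial\Pi_{i-1}$ and $\partial\Pi_i$
meet only in $g_i^+$ and its antipode, and non-consecutive circles are
disjoint. The arcs from $g_i^+$ to $g_{i+1}^+$ therefore form an embedded
circle $C$ of length $\sum\angle(g_i,g_{i+1})$. Suppose this is less than
$2\pi$. As $\partial_TX$ is CAT(1), we may contract $C$ along geodesics to one
of its points, inside a compact set $K$. But $\dim K\leq1$, so the identity of
$C$ extends to a retraction $K\to C$ \cite[Theorem VI.4]{HW}. This is a
contradiction.
\end{proof}

\section{The Artin group $A(4,4,2)$}\label{S2}

Let $a,b,c$ be the generators of $A(4,4,2)$, with $ac=ca$. Take a sphere with
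five punctures $q_1,q_2,q_3,r,r'$. By \cite{All} and \cite[Section~2]{CC},
$A(4,4,2)$ is the group of orientation preserving mapping classes which fix
each $q_i$. Here $b$ is a half twist exchanging $r$ and $r'$, while $a$ and $c$
are Dehn twists about curves enclosing $\{q_1,r\}$ and $\{q_2,r'\}$.

We recall some standard facts \cite{FM}. An essential curve encloses two
punctures, which we call its \emph{type}. Curves, and pairs of disjoint curves,
are determined by their types up to a pure mapping class. The twists about two
disjoint curves generate $\Z^2$, and two such subgroups intersect in the group
generated by their common twists. By the lantern relation, the twist about a
curve is a product of twists about three curves disjoint from it, whose types
are the three pairs of remaining punctures.

Now let $A(4,4,2)$ be a subgroup of a group $G$ as in Lemma~\ref{circuit}, and
scale $X$ so that $\ell(b)=1$. Throughout, $\{i,j,k\}=\{1,2,3\}$. We name the
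translation lengths of the twists as follows:
\[
\{r,r'\}:\ 2,\qquad \{q_j,q_k\}:\ 2\nu_i,\qquad
\{q_i,r\}\text{ and }\{q_i,r'\}:\ p_i .
\]
Thus $p_1=\ell(a)$ and $p_2=\ell(c)$. For two disjoint curves, consider $\hp$
minus the angle between their twists. We call this number
\begin{itemize}
\item $x_i$ for the types $\{r,r'\}$ and $\{q_j,q_k\}$;
\item $y_i$ for the types $\{q_j,q_k\}$ and $\{q_i,r\}$;
\item $z_k$ for the types $\{q_i,r\}$ and $\{q_j,r'\}$.
\end{itemize}
Conjugation by $b$ shows that $r$ and $r'$ may be interchanged here. All nine
numbers lie in $(-\hp,\hp)$.

\begin{prop}\label{constraints}
The numbers above satisfy
\begin{align}
1&=\nu_1\sin x_1+\nu_2\sin x_2+\nu_3\sin x_3,\label{e1}\\
\nu_i&=\sin x_i+p_i\sin y_i,\label{e2}\\
p_i&=2\nu_i\sin y_i+p_j\sin z_k+p_k\sin z_j,\label{e3}
\end{align}
together with the following inequalities.
\begin{itemize}
\item[\rm(P)] In each of the quintuples $(x_i,x_j,y_i,y_j,z_k)$ and
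$(y_i,y_i,z_1,z_2,z_3)$, every signed sum of the five entries with an even
number of minus signs is at most $\hp$.
\item[\rm(T)] The absolute values of any three entries of one of these
quintuples have sum at most $\hp$.
\item[\rm(H)] $|x_1|+|x_2|+|x_3|\leq\hp$ and $|x_i|+2|y_i|\leq\hp$.
\end{itemize}
\end{prop}

\begin{proof}
The equations come from applying Lemma~\ref{char} to the lantern relation for
each type of curve.

Place the punctures on a circle. The five curves around the arcs between
consecutive punctures form a cycle in which neighbours are disjoint. The cyclic
orders $(r,r',q_j,q_k,q_i)$ and $(q_j,q_k,r,q_i,r')$ give the two quintuples.
Inverting a twist changes the signs of the two adjacent entries, and any even
set of sign changes arises by such inversions. So Lemma~\ref{circuit} gives
(P). For (T), choose the signs of three entries freely, and average the two
admissible choices for the other two.

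Next put two punctures at the poles and three on the equator. Take the three
equatorial arcs between punctures and the three meridians through their
midpoints. The curves around these form a cycle of length six, in which each of
the three numbers attached to the polar type occurs twice. Inverting an
equatorial twist changes both signs of one of these numbers. Lemma~\ref{circuit}
gives (H), with poles $\{r,r'\}$ and $\{q_j,q_k\}$ respectively.
\end{proof}

\section{An obstruction in every dimension}\label{S3}

In the setting of Theorem~A, the triangle generates a copy of $A(4,4,2)$
\cite{vdL}, and its generators, being conjugate, have equal translation lengths
in any geometric action of $A_\Gamma$. So Theorem~A follows from the next
statement, whose proof is elementary.

\begin{thm}\label{nosol}
The conditions of Proposition~\ref{constraints} have no solution with all
$\nu_i,p_i$ positive and $p_1=p_2=1$.
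\end{thm}

Suppose that there is one. Put $p=p_3$, $u_i=x_i+y_i$ and $y=\max|y_i|$. By
\eqref{e2}, $u_1$ and $u_2$ are positive. From (P), (T) and (H) we have
\begin{equation}\label{e4}
|u_i|+|u_j|+z_k\leq\hp,\qquad z_1+z_2+z_3+2y\leq\hp,\qquad |u_i|+y\leq\hp .
\end{equation}
Moreover $y>0$. Otherwise $\sin x_i=\nu_i>0$ and $\sum\sin^2x_i=1$, whereas (H)
gives $\sin^2x_1+\sin^2x_2<\sin^2(x_1+x_2)\leq\cos^2x_3$.

\subsection{A bound on $u_1$ and $u_2$}

\begin{lemma}\label{ubound}
We have $u_1,u_2\leq2y$.
\end{lemma}

\begin{proof}
By symmetry, suppose that $u_1>2y$. Put
\[
\zeta_2=\max(z_2,-y),\qquad \zeta_3=\max(z_3,-y),\qquad
\zeta_1=\hp-2y-\zeta_2-\zeta_3 .
\]
By \eqref{e4} and (T) we have $z_i\leq\zeta_i\leq\hp$ for each $i$, and also
$\zeta_3\leq\hp-u_1-u_2$ and $\zeta_2\leq\hp-u_1-|u_3|$. It follows that
$s=\zeta_1+\zeta_2$ and $s'=\zeta_1+\zeta_3$ lie in $(0,\hp)$. Equations
\eqref{e2} and \eqref{e3} give
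\begin{equation}\label{e5}
p_i\cos2y-p_j\sin\zeta_k-p_k\sin\zeta_j\leq t_i,
\end{equation}
where
\begin{align*}
t_i&=2\sin x_i\sin y_i-2p_i(\sin^2y-\sin^2y_i)\\
&=2\sin y\sin(x_i+y_i-y)-2\sin(y-y_i)\big[p_i\sin(y+y_i)-\sin(y-x_i)\big].
\end{align*}
For $i=1,2$ the bracket equals $2\cos(y+y_i-\frac{u_i}2)\sin\frac{u_i}2\geq0$.
Put $w=u_1-y>y$. Since $u_2-y\leq s-w$, we get
\[
t_1\leq2\sin y\sin w,\qquad t_2\leq2\sin y\sin(s-w).
\]
Multiply \eqref{e5} for $i=1$ by $\cos s$, add \eqref{e5} for $i=2$, and divide
by $\sin s$. Using $\zeta_1+\zeta_2+\zeta_3+2y=\hp$, the result is
\[
\sin2y+\cos\zeta_3-p\cos\zeta_2\leq2\sin y\cos w<\sin2y .
\]
Therefore
\begin{equation}\label{e6}
p\cos\zeta_2>\cos\zeta_3 .
\end{equation}

We now bound $t_3$. Put $u=\hp-u_1-\zeta_2$, so that $|u_3|\leq u<\hp$. Since
$t_3$ is unchanged when $x_3$ and $y_3$ both change sign, we may take
$y_3\geq0$. Replacing $x_3$ by $u-y_3$ then does not decrease $t_3$, and turns
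the bracket into $p\sin\eta-\sin(\eta-u)$, where $\eta=y+y_3<u_1$. As
$|\zeta_3|\leq\hp-u_1$, inequality \eqref{e6} gives $p>\sin u_1/\sin(u_1+u)$.
So the bracket is non-negative, because
\[
\sin u_1\sin\eta-\sin(u_1+u)\sin(\eta-u)=\sin u\,\sin(u_1+u-\eta)\geq0 .
\]
Thus $t_3\leq2\sin y\sin(u-y)=2\sin y\sin(s'-w)$. Multiply \eqref{e5} for $i=1$
by $\cos s'$, add \eqref{e5} for $i=3$, and divide by $\sin s'$. This gives
\[
\sin2y-\cos\zeta_3+p\cos\zeta_2\leq2\sin y\cos w<\sin2y ,
\]
contradicting \eqref{e6}.
\end{proof}

\subsection{A trigonometric inequality}

In this subsection $\nu$ and $p$ are free variables. Define
\[
h(\alpha,\beta,\gamma)=\sup_{\nu,p\geq0}\Big(2\nu\sin\alpha+2\nu p\sin\beta
+2p\sin\gamma-\nu^2-\tfrac12p^2\Big).
\]
This is non-decreasing in each argument on $[-\hp,\hp]$. Maximizing first over
all real $p$, we see that
\begin{equation}\label{e7}
h(\alpha,\beta,0)\leq|\sin\alpha|\qquad\text{if }|\alpha|+2|\beta|\leq\hp .
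\end{equation}
For $|\beta|<\frac\pi4$, maximizing over all real $\nu$ and $p$ gives
\[
h\leq h_0:=\frac{\sin^2\alpha+4\sin\alpha\sin\beta\sin\gamma+2\sin^2\gamma}
{\cos2\beta}.
\]

\begin{lemma}\label{trig}
Let $0<B\leq\frac\pi6$, $B\leq U\leq2B$, $\beta\geq-\frac\pi6$ and $\gamma>0$.
Put $\omega=\max(B,|\beta|)$ and $m=\max(U,\omega+\gamma)$. Suppose that each
of
\[
|\alpha|+2\omega,\qquad \alpha+\beta+\gamma+U,\qquad 2\omega+\gamma,\qquad
\omega+2\gamma
\]
is at most $\hp$. Then $h(\alpha,\beta,\gamma)+\cos2m\leq\cos2B+\cos2U$.
\end{lemma}

\begin{proof}
Write $k=\cos2\omega$. Note that $\omega<\frac\pi4$ and $m\leq\frac\pi3$.

\medskip\noindent\emph{Case I: $\omega+\gamma\leq U$.} Then $\gamma\leq\omega$,
and it suffices to show that $h\leq k$. Apart from $\gamma\leq\omega$, we shall
not use the hypothesis $U\leq2B$. We have $\gamma\leq\frac\pi6$ and
$\alpha+\beta\leq\hp-\omega-2\gamma$. By monotonicity we may assume that
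$(\alpha,\beta)$ lies on the segment from
\[
V_1=(\hp-2\omega-2\gamma,\ \omega)\quad\text{to}\quad
V_2=(\hp-2\omega,\ \omega-2\gamma).
\]
If $\omega>\frac\pi6$ then $\beta=\omega$, and we may assume that it is $V_1$.
Along the segment $u=\alpha+\beta$ is constant, and $h_0$ is a constant plus
$(P+Q\sin2\beta)/\cos2\beta$, where $Q$ is constant and
$2P=(2\sin\gamma-\cos u)^2+\sin^2u$. This is a convex function of
$\tan2\beta$. So it is enough to check the endpoints.

At $V_1$, putting $n=\omega+\gamma$, we find
\[
k(k-h_0)=2\sin\gamma\,\big[\sin\gamma\cos2\gamma
+2\sin\omega\cos2n\,(2\cos\omega\cos\gamma-1)\big].
\]
Here $2\cos\omega\cos\gamma\geq1$, and $\cos2n\geq-\sin\gamma$ since
$2n\leq\hp+\gamma$. So the bracket is at least $\sin\gamma$ times
\[
2\cos\gamma\,(\cos\gamma-\sin2\omega)+2\sin\omega-1 .
\]
If $\omega\geq\frac\pi6$ this is non-negative, as $\cos\gamma\geq\sin2\omega$.
If $\omega\leq\frac\pi6$ it is at least its value at $\gamma=\omega$, which is
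$(1-2\sin\omega)k\geq0$.

At $V_2$, where $\omega\leq\frac\pi6$, put $\chi=\omega-\gamma$. Then
\[
(k-h_0)\cos2\beta=2\sin\gamma\,\big[2k\big(\sin\gamma\cos\chi
+\cos\gamma\sin\chi\,(2\cos\chi-1)\big)-\sin\gamma\big].
\]
This is non-negative, since $2k\geq1$ and
$\tan\gamma\tan\frac\chi2\leq2\cos\chi-1$ for $\gamma,\chi\in[0,\frac\pi6]$.

\medskip\noindent\emph{Case II: $m=\omega+\gamma>U$.} We deform the parameters
without decreasing
\[
\Phi=h+\cos2m-\cos2U ,
\]
and show that $\Phi\leq\cos2B$ at the end. This holds if we reach Case~I, and
by \eqref{e7} it holds if we reach $\gamma=0$.

Let $(\nu,p)$ be the unique maximizing pair. The derivatives of $h$ may be
computed with this pair held fixed. Either $p=0$ or
$p=2\sin\gamma+2\nu\sin\beta$, and either $\nu=0$ or
$\nu=\sin\alpha+p\sin\beta$. If both are positive then
\begin{equation}\label{e8}
\nu\cos2\beta=\sin\alpha+2\sin\gamma\sin\beta .
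\end{equation}
As $\sin\alpha,\sin\gamma\leq k\leq\cos2\beta$, we always have
$\nu\leq1+2\sin\omega$. We claim that
\begin{equation}\label{e9}
p\cos\gamma\leq\sin2m+\nu\cos\alpha .
\end{equation}
This is clear if $p=0$. Otherwise, since $\cos\alpha\geq\sin2\omega$, the right
side minus the left is at least
$2\sin\omega\,[\cos(\omega+2\gamma)-\nu(\cos\gamma-\cos\omega)]$, which is
non-negative if $\gamma\geq\omega$. For
$0\leq\gamma\leq\min(\omega,\hp-2\omega)$ the function
\[
\cos(\omega+2\gamma)-(1+2\sin\omega)(\cos\gamma-\cos\omega)
\]
is decreasing in $\gamma$, because
$\sin(\omega+2\gamma)\geq\sin3\gamma\geq2\sin\gamma$. At the right endpoint it
equals $\cos3\omega\geq0$ if $\omega\leq\frac\pi6$, and $0$ otherwise. This
proves \eqref{e9}.

Now decrease $\gamma$ and increase $\alpha$ at the same rate. By \eqref{e9},
$\Phi$ does not decrease. We are done unless we reach $\alpha=\hp-2\omega$,
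where $\beta+\gamma+U\leq2\omega$. There are then two possibilities.

\smallskip\noindent(i) $\beta=\omega$. Then $B\leq U\leq\omega-\gamma$, so it
suffices to show that $h_0+\cos2m\leq2\cos2(\omega-\gamma)$. On expanding, this
becomes
\[
(k+k^{-1})\sin\gamma\leq2\sin\omega\,(3\cos\omega\cos\gamma-1).
\]
By monotonicity we need only check $\gamma=\min(\omega,\hp-2\omega)$. For
$\omega\leq\frac\pi6$ the inequality then reads $1\leq k+2k^2$, which holds as
$k\geq\frac12$. For $\omega\geq\frac\pi6$ it reads $4k^2+2\sin\omega\leq2$,
which holds as $4k^2\leq2k=2-4\sin^2\omega\leq2-2\sin\omega$.

\smallskip\noindent(ii) $\beta<\omega$. Decrease $\gamma$ and increase $U$ at
the same rate. The derivative of $\Phi$ is $2(\sin2m+\sin2U-p\cos\gamma)$. If
$\beta\leq0$ this is non-negative, as $p\cos\gamma\leq\sin2\gamma\leq\sin2m$.
If $\beta>0$ then $\omega=B$ and $\gamma\leq B-\beta$. Hence
$2\sin\gamma\sin\beta\leq\cos2\beta-\cos2B$, and $\nu\leq1$ by \eqref{e8}. Then
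\eqref{e9} gives $p\cos\gamma\leq\sin2m+\sin2B\leq\sin2m+\sin2U$. So we may
continue until $\gamma=0$ or $\omega+\gamma=U$. In the second event
$2\gamma\leq\omega-\beta\leq2\omega$, and Case~I applies.
\end{proof}

\subsection{Proof of Theorem \ref{nosol}}

We return to our solution, and assume that $u_1\geq u_2$. Put $B=u_1/2$,
$D=u_2/2$ and $U=B+D$. By Lemma~\ref{ubound} and \eqref{e4} we have
$u_1\leq\min(2y,\hp-y)$, so $B\leq y$ and $B\leq\frac\pi6$. Let
\[
J=2\nu_3\sin x_3+2\nu_3p\sin y_3+p(\sin z_1+\sin z_2)-\nu_3^2-\tfrac12p^2 .
\]
By \eqref{e2} and \eqref{e3} for $i=3$, we have
$J=\nu_3\sin x_3+\frac12p(\sin z_1+\sin z_2)$. Adding \eqref{e1} to the average
of \eqref{e3} for $i=1,2$ therefore gives
\begin{equation}\label{e10}
2=\nu_1^2+\nu_2^2+\sin z_3+J .
\end{equation}

We claim that $J+\sin z_3\leq\cos2B+\cos2U$. Put $\alpha=x_3$ and
$\gamma=(z_1+z_2)/2$. By (T) and (H),
$|\alpha|\leq\hp-2\max(B,|y_3|)$. If $\gamma\leq0$, then $J\leq\cos2B$ by
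\eqref{e7}, and $\sin z_3\leq\cos2U$ by \eqref{e4}. If $\gamma>0$, put
$\beta=\max(y_3,-\frac\pi6)$, so that $J\leq h(\alpha,\beta,\gamma)$. We check
the remaining hypotheses of Lemma~\ref{trig}. We have $\alpha+\beta\leq|u_3|$,
since $\alpha<\frac\pi6$ if $y_3<-\frac\pi6$. Averaging the first inequality of
\eqref{e4} for $k=1,2$ then gives $\alpha+\beta+\gamma+U\leq\hp$. The last two
bounds follow from (T), as $\omega\leq y$. Finally $z_3\leq\hp-2m$ by
\eqref{e4}, and the claim follows from the lemma.

For $i=1,2$ we have $\nu_i\leq2\sin(u_i/2)$, with equality only if $x_i=y_i$.
So \eqref{e10} yields
\[
2\leq4\sin^2B+4\sin^2D+\cos2B+\cos2U=2-2\sin D\,\big(\sin(2B+D)-2\sin D\big).
\]
Since $0<D\leq B\leq\frac\pi6$, we have $\sin(2B+D)\geq\sin3D\geq2\sin D$, with
equality only if $B=D=\frac\pi6$. Hence $x_i=y_i=\frac\pi6$ and $\nu_i=1$ for
$i=1,2$.

Now \eqref{e1} gives $x_3=0$, and \eqref{e2} gives $y_3>0$. Put
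$g=\sin z_1+\sin z_2$. By \eqref{e4}, $z_3\leq-\frac\pi6$, so \eqref{e3} for
$i=1,2$ gives $pg\geq1$. For $i=3$ it gives $p\cos2y_3=g$. Thus
$g^2\geq\cos2y_3$. But $z_1,z_2\leq\frac\pi6-y_3$ by \eqref{e4}, so
$0<g\leq\cos y_3-\sqrt3\sin y_3$, and
\[
g^2<(\cos y_3-\sin y_3)(\cos y_3+\sin y_3)=\cos2y_3 .
\]
This contradiction proves Theorem~\ref{nosol}, and with it Theorem~A.\qed

\section{Non-positive curvature without Euclidean triangles}\label{S4}

Theorem~B rests on the following supply of blocks.

\begin{prop}\label{blocks}
Let $M$ be a finite set of integers $\geq3$, and let $\varepsilon>0$. There is
a compact locally CAT(0) space $E$ with $\pi_1E=\Z$, whose base point $o$ has a
neighbourhood isometric to a half-open interval ending at $o$. For each
$m\in M\cup\{2\}$ there is a compact locally CAT(0) space $N_m$, of dimension
at most $6$, with $\pi_1N_m=A(m)=\<a,b\>$ and the following properties.
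\begin{enumerate}
\item $N_m$ contains two locally convex copies $E_a$, $E_b$ of $E$. They meet
only in their common base point $o$, and carry the generators $a$ and $b$.
\item Near $o$, the space $N_m$ is a Euclidean sector bounded by $E_a$ and
$E_b$. Its angle $\varphi_m$ is at least $\pi-\frac\pi m-\varepsilon$, and
$\varphi_2=\hp$.
\end{enumerate}
\end{prop}

Once $E$ is constructed we take $N_2=E\times E$. For $m\geq3$ the block comes
from a product of three factors. A cone on a finite graph provides the angle. A
truncated hyperbolic plane and a line make the action proper. We then alter the
metric in the cusps, so that each generator preserves a convex set ending in
sharp tips.

\subsection{A finite graph for $A(m)$}

Fix $m\geq3$, and put $\Delta=(a,b)_m$. For $7\leq q\leq\infty$, let
$\mathcal T_q$ be the tessellation of the hyperbolic plane by regular $m$-gons
with $q$ at each vertex. (They are ideal if $q=\infty$.) Fix an edge $e_0$, and
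let $a$ and $b$ rotate $\mathcal T_q$ by one step anticlockwise about its two
ends $\xi_a$ and $\xi_b$. The edges $e_0,ae_0,abe_0,\dots$ run around one face
at $e_0$, and $e_0,be_0,bae_0,\dots$ run around the other in the same sense. So
this defines an action of $A(m)$. The element $\Delta$ acts trivially if $m$ is
even, and as the half turn about the midpoint of $e_0$ if $m$ is odd.

For $q=\infty$ this is the usual action of $A(m)$ modulo its centre, as a
triangle group of type $(\frac m2,\infty,\infty)$ or $(2,m,\infty)$. Put
$c(j)=b$ if $m$ and $j$ are both odd, and $c(j)=a$ otherwise. For
$s\in\{a,b\}$, we have $g\xi_s=\xi_a$ precisely when $g\in\<a\>\Delta^j$ and
$s=c(j)$ for some $j$. In particular there is an equivariant map from the
vertices of $\mathcal T_\infty$ to those of $\mathcal T_q$.

\begin{lemma}\label{graph}
For each $N$ there is a finite graph $\Lambda$ with an action of $A(m)$, an
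edge $e$ with ends $v_a,v_b$, and sets of vertices $O_\xi$ indexed
equivariantly by the vertices $\xi$ of $\mathcal T_\infty$, with
$v_a\in O_{\xi_a}$ and $v_b\in O_{\xi_b}$, such that:
\begin{enumerate}
\item every circuit has at least $2m$ edges, and distinct points of $O_\xi$ are
at least $m$ edges apart;
\item $a$ fixes $v_a$ and cyclically permutes the edges at $v_a$, of which
there are at least $N$;
\item $\Delta^jv_{c(j)}\neq v_a$ for $0<|j|<N$.
\end{enumerate}
The same holds with $a$ and $b$ interchanged.
\end{lemma}

\begin{proof}
Take a finite $q\geq\max(N,7)$. Let $\Sigma$ be the closed surface obtained
from $\mathcal T_q$ by dividing by a torsion free normal subgroup of finite
index in its group of orientation preserving symmetries. By residual
finiteness, we may assume that closed edge paths in $\Sigma$ of length less
than $2m$ lift to closed paths. We may also assume that the number $n$ of faces
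exceeds $N$, and exceeds the number of faces enclosed by any circuit of length
less than $2m$ in $\mathcal T_q$.

In $H_1(\Sigma^{(1)};\Z/n)$, identify the boundaries of all the oriented faces
with one another. The quotient is $\Z/n\oplus H_1(\Sigma;\Z/n)$, the first
summand being generated by the common class $f$ of the faces. Let
$\Lambda\to\Sigma^{(1)}$ be the corresponding regular covering. Orientation
preserving symmetries of $\Sigma$ lift to $\Lambda$, and their lifts commute
with the deck transformation $f$.

Let $e$ lie over $e_0$, and lift $a$ and $b$ so that they fix the corresponding
ends $v_a$ and $v_b$ of $e$. The two paths $e,ae,abe,\dots$ and
$e,be,bae,\dots$ project to paths running around faces in the same sense. So
$(a,b)_m$ and $(b,a)_m$ both carry $e$ to $f^{\pm1}e$, with the same sign.
They cover the same symmetry of $\Sigma$, so they are equal, and $A(m)$ acts.
Moreover $\Delta^jv_{c(j)}=f^{\pm j}v_a$. This gives (3), and (2) is clear.

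Let $O_\xi$ be the fibre over the image of $\xi$ in $\Sigma$. A circuit in
$\mathcal T_q$ encloses a convex face, so it has at least $m$ edges. This gives
the second half of (1). A circuit in $\Lambda$ with fewer than $2m$ edges gives
a closed path without backtracking in $\mathcal T_q$, which is too short to
contain two circuits and so is simple. It encloses $k$ faces with $0<k<n$, and
its class $\pm kf$ is non-zero. This is a contradiction.
\end{proof}

\subsection{The space $E$}

This depends on positive constants $\lambda,\eta,\theta_0$ and $\ell$, which
will be chosen below and are the same for all $m\in M$.

Give $[0,1]\times\R$ the metric $d\rho^2+(\lambda+\rho)^2d\theta^2$. It is the
universal cover of a plane annulus, and the line $\rho=0$ is a geodesic. Let
$D$ be the region bounded by this line and the two tangents to it from the
\emph{tip} $(1,0)$. Then $D$ lies in $|\theta|<\hp$, and has angle
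$2\arcsin\frac{\lambda}{1+\lambda}$ at the tip. Form a CAT(0) space $L$ by
attaching to the line $\rho=0$, for each $k\in\Z$, a separate copy $D_k$ of $D$
translated by $k\theta_0$.

Let $\beta^+$ and $\beta^-$ be the Busemann functions on $L$ of the ends
$\theta\to\pm\infty$ of the line, normalized to vanish at the tip of $D_0$.
They are convex and $1$-Lipschitz. Put
\[
F=\{(x,t)\in L\times\R:\ \eta\beta^-(x)\leq t\leq-\eta\beta^+(x)\}.
\]
This is a closed convex set. The isometry $g$ which adds $\theta_0$ to $\theta$
and $\eta\lambda\theta_0$ to $t$ acts freely and cocompactly on it. Hence, for
some $\kappa$,
\begin{equation}\label{e11}
|t-\eta\lambda\theta|\leq\kappa\quad\text{on }F .
\end{equation}
The \emph{tip} of $F$ is the point $x_0$ with $t=0$ over the tip of $D_0$. On
$F$ we have $|t|\leq\eta\,d_L(x,x_0)$. So every direction in $F$ at the tip is
within the angle
\[
\delta=\arcsin\tfrac{\lambda}{1+\lambda}+\arctan\eta
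\]
of $-\partial_\rho$. Let $E$ be $F/\<g\>$ with a segment of length $\ell$
attached at the tip, and let $o$ be the free end of this segment. The dimension
of $E$ is at most $3$.

\subsection{The blocks for $m\geq3$}

First choose $\ell>1$ so that
$2\arcsin(\ell^{-1}\cos\frac\pi{2m})\geq\pi-\frac\pi m-\varepsilon$ for all
$m\in M$. Then choose $\lambda$ and $\eta$ so that
\begin{equation}\label{e12}
\delta<\arccos\big(\ell^{-1}\cos\tfrac\pi{2m}\big)-\tfrac\pi{2m}
\qquad(m\in M).
\end{equation}
Put $R=2\max M+1$ and $G_0=2(\lambda+R)$. It remains to choose a small scale
$\tau$, which determines $\theta_0$, and then a large $N$.

\paragraph{The cone.} Give each edge of the graph $\Lambda$ of
Lemma~\ref{graph} length $\pi/m$. Let $Y$ be the closed ball of radius $R$
about the apex of the Euclidean cone on $\Lambda$. It is compact and CAT(0).
Points of $O_\xi$ are at least $\pi$ apart, so the radii through them form a
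convex set. The distance $\rho_\xi\colon Y\to[0,R]$ to this set is a convex
function.

In the sector over $e$, take the point of the bisector at distance $2$ from
both sides, and drop the perpendiculars to the radii through $v_a$ and $v_b$.
Let $y_a$ and $y_b$ be their midpoints. Then $d(y_a,y_b)=2\cos\frac\pi{2m}$.
At $y_a$, the segment $[y_a,y_b]$ makes the angle $\pi-\frac\pi{2m}$ with the
perpendicular from $y_a$ to the radius through $v_a$. The $\<a\>$-orbit of this
perpendicular is a star $T_a$ with at least $N$ legs of length $1$. Near $T_a$,
the space $Y$ is the product of a star and an interval, and $\rho_{\xi_a}$ is
the distance in the star from its centre.

\paragraph{The cusps.} About each vertex of $\mathcal T_\infty$ take the
horoball whose boundary is translated through a distance $t_0$ by the one-step
rotation. Choose $t_0$ so small that, for all $m\in M$, these horoballs are
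disjoint and $e_0$ meets only two of them. Scale the hyperbolic metric by
$\tau$, and put $\theta_0=\tau t_0/G_0$. Each horoball now has coordinates
$(s,\theta)$, $s\geq0$, with metric $ds^2+G_0^2e^{-2s/\tau}d\theta^2$, in which
the one-step rotation adds $\theta_0$ to $\theta$. At $\xi_a$ and $\xi_b$ we
take $e_0$ to be $\theta=0$. Let $S$ be the plane with the open horoballs
$s>s_1=\tau\log(2G_0/\lambda)$ removed.

Give $Y\times S$ the product metric, except over the horoball at each $\xi$,
where we use
\[
dy^2+ds^2+G_\xi^2\,d\theta^2,\qquad
G_\xi(y,s)=\max\{G_0e^{-s/\tau},\ \lambda+\rho_\xi(y)\}.
\]
The function $G_\xi$ is convex on $Y\times[0,s_1]$. It equals its first term
near $s=0$ and its second near $s=s_1$. So the metric is well defined and
locally CAT(0), and hence CAT(0). It is invariant under the diagonal action of
$A(m)$.

Let $Z=Y\times S\times\R$, where $a$ and $b$ both add $\eta\lambda\theta_0$ to
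the last coordinate $t$. The group $A(m)$ modulo its centre acts properly and
cocompactly on $S$, and the centre does so on $\R$. Thus $A(m)$ acts
geometrically on the $5$-dimensional CAT(0) space $Z$. The action is free, as
$A(m)$ is torsion free.

\paragraph{The copies of $F$.} In the horoball at $\xi_a$, consider the subset
of $Y\times S$ given by $y\in T_a$ and $s=s_1$. Locally it is a factor of a
product, so it is convex. It consists of copies of the strip
$d\rho^2+(\lambda+\rho)^2d\theta^2$, one for each leg, glued along $\rho=0$.
Map $D_k$ into the strip over the leg through $a^ky_a$. If $N\theta_0>\pi$, the
regions in any one strip are disjoint, and $L$ embeds as a convex subset. We
obtain a convex copy $F_a\subset Z$ of $F$, on which $a$ acts as $g$. Define
$F_b$ likewise.

Suppose that $hF_s$ meets $F_a$, where $h\in A(m)$ and $s\in\{a,b\}$. Then
$h\xi_s=\xi_a$, so $h\in\<a\>\Delta^j$ and $s=c(j)$ for some $j$, and
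$\Delta^jF_s$ meets $F_a$. If $0<|j|<N$, these two sets have disjoint
projections to $Y$, by parts (1) and (3) of Lemma~\ref{graph}. Also $\Delta^j$
preserves $\theta$ and adds $jm\eta\lambda\theta_0$ to $t$. So by \eqref{e11}
they are disjoint for $|j|\geq N$, provided that
$N\eta\lambda\theta_0>2\kappa$. Therefore $j=0$. By symmetry, $F_a/\<a\>$ and
$F_b/\<b\>$ embed disjointly in $Z/A(m)$.

\paragraph{The sector at $o$.} Let $o_a$ and $o_b$ be the tips of $F_a$ and
$F_b$, and let $I=e_0\cap S$. The subspace $Y\times I\times\{0\}$ is convex in
$Z$ and has the product metric. The points $o_a,o_b$ lie in it, over $y_a,y_b$
and the two ends of $I$. The length of $I$ is proportional to $\tau$. Hence, as
$\tau\to0$, the length of $[o_a,o_b]$ decreases to $2\cos\frac\pi{2m}$, and its
angle with $-\partial_\rho$ at either end tends to $\pi-\frac\pi{2m}$. These
quantities do not depend on $N$.

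Attach to $[o_a,o_b]$ a Euclidean triangle with this segment as base, with apex
$o$, and with two sides of length $\ell$. Do the same along all translates of
the segment, and call the resulting CAT(0) space $\widehat Z$. The apex angle
$\varphi_m$ is at least $\pi-\frac\pi m-\varepsilon$, by the choice of $\ell$.
The base angle tends to $\arccos(\ell^{-1}\cos\frac\pi{2m})$ as $\tau\to0$.

In the space of directions at $o_a$, the triangle contributes an arc attached
at the direction of $[o_a,o_b]$. By \eqref{e12} we can therefore fix $\tau$ so
that, for all $m\in M$, the side $[o_a,o]$ makes angle $\pi$ with every
direction of $F_a$ at $o_a$. Then $F_a\cup\<a\>[o_a,o]$ is convex in
$\widehat Z$, and similarly for $b$. Finally fix $N$ large enough for the two
conditions above. The space $N_m=\widehat Z/A(m)$ has the properties listed in
Proposition~\ref{blocks}.\qed

\subsection{Proof of Theorem B}

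Choose $\varepsilon\leq\frac\pi6$ so that
$3\varepsilon\leq\pi(1-\frac1m-\frac1n-\frac1p)$ for every triangle of
$\Gamma$. Apply Proposition~\ref{blocks} to the labels of $\Gamma$. Take a copy
$E_s$ of $E$ for each vertex $s$, and join these at $o$. For each edge $st$,
attach a copy of $N_{m_{st}}$ along $E_s\vee E_t$. The result is a compact
space $X$, and $\pi_1X=A_\Gamma$ by van Kampen's theorem.

A point other than $o$ lies in at most one $E_s$. So it has a neighbourhood
obtained by gluing CAT(0) spaces along a convex subset. A neighbourhood of $o$
is a ball in the Euclidean cone on $\Gamma$, where the edge $st$ has length
$\varphi_{m_{st}}\geq\hp$. Circuits with four or more edges therefore have
length at least $2\pi$. A triangle has length at least
$3\pi-\pi(\frac1m+\frac1n+\frac1p)-3\varepsilon\geq2\pi$. Thus $X$ is locally
CAT(0).\qed

\section{Consequences and open questions}\label{S5}

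\begin{proof}[Proof of Corollary C]
Among Artin groups with at most three generators, Theorem~B covers all but the
groups $A(m,n,p)$ with $\frac1m+\frac1n+\frac1p\geq1$. When the inequality is
strict these are of finite type, and are CAT(0) by T.~Brady \cite{Bra}. The
group $A(3,3,3)$ is CAT(0) by \cite{BM}, and $A(6,3,2)$ by Hanham \cite{Han}
(see the introduction of \cite{BC}). The group $A(4,4,2)$ has finite index in
the quotient of the braid group $A(3,3,2)$ by its centre \cite{CC}. This
quotient is CAT(0): it acts geometrically on the factor $Y$ of the minset
$Y\times\R$ of a central element. The 4-generator example was given after
Theorem~A.
\end{proof}

Brady and Crisp asked for the CAT(0) dimension of their exceptional groups.
Suppose that we allow proper semi-simple actions on arbitrary CAT(0) spaces,
and measure these by covering dimension, as in \cite{Bri}. The answer then
follows quickly from work of Delucchi, Paolini and Salvetti \cite{DPS} and the
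method of \cite{Bra,BM2}.

\begin{prop}
In this sense, $A(m,n,2)$ has CAT(0) dimension exactly $3$ for all odd
$m,n\geq3$.
\end{prop}

\begin{proof}
The lower bound is \cite[Theorem 3.1]{BC}. Let $w$ be a Coxeter element of the
associated Coxeter group. By \cite{DPS}, the noncrossing partition poset
$[1,w]$ is a lattice of rank $3$, and its interval complex $K$ has fundamental
group $A(m,n,2)$. Give each $3$-simplex of $K$ the shape of the orthoscheme
with vertices $(0,0,0)$, $(1,0,0)$, $(1,1,0)$, $(1,1,1)$. As in \cite{BM2},
each maximal chain contributes a lune of angle $\pi/3$ to the link of the only
vertex. This link is the spherical suspension of the incidence graph between
the elements of ranks $1$ and $2$, with edges of length $\pi/3$. The graph is
bipartite, and has no $4$-circuit by the lattice property. So $K$ is locally
CAT(0). It has finitely many shapes, so the deck transformations are
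semi-simple \cite[II.6.6]{BH}.
\end{proof}

For the groups of infinite type the complex $K$ is not locally finite, while
our compact spaces have dimension greater than $3$. We have not been able to
achieve both properties at once.

\begin{question}
Is every group of Theorem~B, and in particular $A(7,3,2)$, the fundamental
group of a compact locally CAT(0) $3$-complex?
\end{question}

Theorem~A shows that Theorem~B cannot be extended to all $2$-dimensional Artin
groups. It does not decide which graphs with Euclidean triangles give CAT(0)
groups, and it says nothing about the triangle $(3,3,3)$.

\begin{question}
Is every Artin group with all labels at least $3$ a CAT(0) group? What about
the complete graph on four vertices with all labels $3$?
\end{question}

Finally, Lemma~\ref{circuit} uses cocompactness, and the relations of
Section~\ref{S2} use the whole of $A(4,4,2)$.

\begin{question}
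Do the groups of Theorem~A have finite CAT(0) dimension? Do they have CAT(0)
subgroups of finite index?
\end{question}

\begin{thebibliography}{99}

\bibitem{AB} S. Alexander and R. Bishop, Warped products of Hadamard spaces,
\emph{Manuscripta Math.} 96 (1998).

\bibitem{All} D. Allcock, Braid pictures for Artin groups,
\emph{Trans. Amer. Math. Soc.} 354 (2002).

\bibitem{BC} N. Brady and J. Crisp, Two-dimensional Artin groups with CAT(0)
dimension three, \emph{Geom. Dedicata} 94 (2002); arXiv:math/0012102.

\bibitem{Bra} T. Brady, Artin groups of finite type with three generators,
\emph{Michigan Math. J.} 47 (2000).

\bibitem{BM} T. Brady and J. McCammond, Three-generator Artin groups of large
type are biautomatic, \emph{J. Pure Appl. Algebra} 151 (2000).

\bibitem{BM2} T. Brady and J. McCammond, Braids, posets and orthoschemes,
\emph{Algebr. Geom. Topol.} 10 (2010).

\bibitem{Bri} M. Bridson, Length functions, curvature and the dimension of
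discrete groups, \emph{Math. Res. Lett.} 8 (2001).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem{CC} R. Charney and J. Crisp, Automorphism groups of some affine and
finite type Artin groups, \emph{Math. Res. Lett.} 12 (2005);
arXiv:math/0408412.

\bibitem{CD} R. Charney and M. Davis, The $K(\pi,1)$-problem for hyperplane
complements associated to infinite reflection groups,
\emph{J. Amer. Math. Soc.} 8 (1995).

\bibitem{Cr} J. Crisp, On the CAT(0) dimension of 2-dimensional
Bestvina--Brady groups, \emph{Algebr. Geom. Topol.} 2 (2002).

\bibitem{CP} J. Crisp and L. Paoluzzi, On the classification of CAT(0)
structures for the 4-string braid group, \emph{Michigan Math. J.} 53 (2005).

\bibitem{DPS} E. Delucchi, G. Paolini and M. Salvetti, Dual structures on
Coxeter and Artin groups of rank three, arXiv:2206.14518.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups},
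Princeton University Press, 2012.

\bibitem{Hae} T. Haettel, XXL type Artin groups are CAT(0) and acylindrically
hyperbolic, \emph{Ann. Inst. Fourier} 72 (2022); arXiv:1905.11032.

\bibitem{Han} P. Hanham, \emph{The CAT(0) dimension of 3-generator Artin
groups}, PhD thesis, University of Southampton, 2002.

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton
University Press, 1941.

\bibitem{KL} M. Kapovich and B. Leeb, Actions of discrete groups on
nonpositively curved spaces, \emph{Math. Ann.} 306 (1996).

\bibitem{Kl} B. Kleiner, The local structure of length spaces with curvature
bounded above, \emph{Math. Z.} 231 (1999).

\bibitem{vdL} H. van der Lek, \emph{The homotopy type of complex hyperplane
complements}, PhD thesis, Nijmegen, 1983.

\bibitem{OAI} OpenAI, An Artin group with no geometric CAT(0) action, preprint,
September 2026, \texttt{github.com/openai/math}.

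\end{thebibliography}

\end{document}
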